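# The price of tractability in convex recovery

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an unconditional lower bound on the number of Gaussian measurements needed by *every* regularizer that has a semidefinite representation of a given size. The bound applies to arbitrary atomic sets and depends only on moments of the inner product of two random atoms. For rank-one tensors in $(\mathbb R^n)^{\otimes k}$, the optimal number of measurements at size $R$ is $n^{k/2}/(\log R)^{k/2-1}$, up to powers of $\log n$, and theta bodies attain it. The method also shows that the cut polytope has semidefinite extension complexity $2^{\Theta(n)}$. The main tool is a new hypercontractive inequality for the negative part of a matrix-valued function.

## 1. Introduction

Let $\Phi$ be an $m\times p$ standard Gaussian matrix. A convex function $f:\mathbb R^p\to\mathbb R\cup\{+\infty\}$ *recovers* $x$ if $f(x)<\infty$ and $x$ is the unique solution of
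$$\min f(w)\quad\text{subject to}\quad \Phi w=\Phi x .$$

Chandrasekaran, Recht, Parrilo and Willsky [CRPW] studied this program when $x$ is a sum of a few atoms. The natural regularizer, the atomic norm, is often intractable, notably for tensors and cut matrices. They proposed semidefinite relaxations by theta bodies and asked how to quantify the resulting loss in measurements. We show that, for several basic models, a polynomial loss is unavoidable for all semidefinite programs of polynomial size.

A convex set has **size at most $R$** if it is an affine image of an affine section of the cone of $R\times R$ positive semidefinite matrices. A convex function has size at most $R$ if all its sublevel sets do. This covers linear, second-order cone and semidefinite formulations, with arbitrary real coefficients and no symmetry assumption.

### Previous results

The strongest results I know are the following. They are cited from memory.

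- **A given regularizer.** The Gaussian width bound of [CRPW] is sharp for each fixed $f$ (Amelunxen–Lotz–McCoy–Tropp 2014; Stojnic 2013). Chandrasekaran–Jordan (2013) computed tradeoffs for particular relaxations.
- **Combinations of norms.** Oymak–Jalali–Fazel–Eldar–Hassibi (2015) and Mu–Huang–Wright–Goldfarb (2014) showed that combinations of the standard norms are suboptimal for sparse low-rank matrices and for tensors.
- **Sum of squares.** For tensor PCA and completion, the scale $n^{k/2}$ appears in upper and lower bounds for this particular hierarchy (Hopkins–Shi–Steurer; Barak–Moitra; Potechin–Steurer; Hopkins–Kothari–Potechin–Raghavendra–Schramm–Steurer; Potechin–Rajendran). Subexponential upper bounds for tensor PCA are due to Raghavendra–Rao–Schramm, Bhattiprolu–Guruswami–Lee and Wein–El Alaoui–Moore.
- **Other evidence of hardness.** There are lower bounds for low-degree polynomials (Kunisky–Wein–Bandeira; Luo–Zhang) and reductions from conjecturally hard problems (Berthet–Rigollet; Brennan–Bresler).
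- **Arbitrary formulations.** Lee–Raghavendra–Steurer (2015) proved that the cut polytope has size $2^{\Omega(n^{2/13})}$. Their method uses worst-case objectives, whereas recovery is governed by random ones. For random constraint satisfaction, Brown-Cohen–Raghavendra (2020) treated linear programs.

### New results

**Theorem 1 (all atomic sets, all semidefinite regularizers).** For each $\varepsilon\in(0,1)$ there are $c_\varepsilon,C_\varepsilon>0$ with the following property. Let $X$ be a finitely supported random unit vector in $\mathbb R^p$, and let $X'$ be an independent copy. Let $R\ge p\ge2$ and $\Lambda\ge C_\varepsilon\log p$, and suppose that
$$\big(\mathbb E|\langle X,X'\rangle|^j\big)^{1/j}\le j/\Lambda\qquad\text{for all integers }1\le j\le15\log_2R. \tag{1}$$
Let $x=\sum_{i=1}^r c_iX_i$, where the $c_i>0$ are fixed and the $X_i$ are independent copies of $X$, independent of $\Phi$. If
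$$m\le c_\varepsilon\,\frac{\Lambda\min(r,\Lambda)}{\log p},$$
then every convex $f$ of size at most $R$ recovers $x$ with probability at most $\varepsilon$.

For $n\times n$ matrices of rank $r\le n$, one can take $\Lambda=n$. The resulting bound $crn/\log n$ is within a logarithm of the nuclear norm bound in [CRPW]. For tensors the theorem reveals a polynomial gap.

**Theorem 2 (the tradeoff for tensors).** Fix $k\ge3$ and $\varepsilon\in(0,1)$, and let $n$ be large.

**(a)** Let $n^k\le R\le2^n$ and $\Lambda=n(n/\log R)^{k/2-1}$. If $m\le c_{k,\varepsilon}\Lambda\min(r,\Lambda)/\log n$, then every convex $f$ of size at most $R$ recovers a sum of $r$ independent uniform rank-one sign tensors in $(\mathbb R^n)^{\otimes k}$ with probability at most $\varepsilon$.

**(b)** For $1\le\ell\le n$, the theta-body norm of level $2k\ell$ has size at most $(kn+1)^{2k\ell}$. It recovers any fixed rank-one tensor with probability at least $1-e^{-cm}$ once
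$$m\ge C_k\,n(n/\ell)^{k/2-1}\sqrt{\log(2n/\ell)}.$$

Thus, for $n^{C_k}\le R\le 2^n$, the optimal number of measurements for rank-one tensors is
$$\frac{n^{k/2}}{(\log R)^{k/2-1}}\,(\log n)^{\pm O_k(1)},$$
and the hierarchy proposed in [CRPW] is optimal up to logarithms among all semidefinite regularizers.

For $k=3$, the atomic norm needs $O(n)$ measurements, while every regularizer of polynomial size needs $\Omega((n/\log n)^{3/2})$. For $0<\delta<1/2$, the size needed to reach $n^{3/2-\delta}$ measurements is $\exp(n^{2\delta+o(1)})$.

**Corollary 3 (sparse and low rank).** For $1\le s\le n$ there is a distribution on matrices $uv^T$, with $u,v\in\mathbb R^n$ both $s$-sparse, such that the following holds. If $R\ge n^2\ge4$ and
$$1\le m\le c_\varepsilon\min(n,\ s^2/\log R)/\log n,$$
then every convex $f$ of size at most $R$ succeeds with probability at most $\varepsilon$.

These matrices have $O(s)$ degrees of freedom. Yet no regularizer of polynomial size beats the better of the $\ell_1$ and nuclear norms by more than logarithmic factors.

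**Theorem 4 (cut polytope).** There is $c>0$ such that, for all large $n$, every semidefinite representation of $\mathrm{CUT}_n=\operatorname{conv}\{ss^T:s\in\{\pm1\}^n\}$ has size at least $2^{cn}$.

This is optimal up to the value of $c$, since the polytope has $2^{n-1}$ vertices.

**Method.** We apply the pseudo-calibration construction of Barak–Hopkins–Kelner–Kothari–Moitra–Potechin to the matrix variable of an arbitrary semidefinite program. The usual difficulty is to prove that the resulting matrix is positive semidefinite. Section 2 shows that, after adding noise, this holds automatically up to an exponentially small error. Moment conditions like (1) are familiar from the low-degree literature, for example Brennan–Bresler–Hopkins–Li–Schramm.

**Notation.** We write $|\cdot|$ for the Euclidean or Frobenius norm, $\|\cdot\|$ for the operator norm and $\|\cdot\|_{S_q}$ for the Schatten norm. For a random scalar, vector or matrix, $\|Y\|_j=(\mathbb E|Y|^j)^{1/j}$. The negative part of a symmetric matrix $H$ is $H_-\succeq0$.

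## 2. One-sided matrix hypercontractivity

Let $\xi$ be uniform on $\{\pm1\}^N$, and put $\xi^S=\prod_{i\in S}\xi_i$. Let $F(\xi)=\sum_S\hat F(S)\xi^S$ take values in the real symmetric $R\times R$ matrices. The noise operator $T_\rho$ multiplies $\hat F(S)$ by $\rho^{|S|}$. Define the block matrix
$$M_\tau(F)=\big(\tau^{|S|+|S'|}\hat F(S\triangle S')\big)_{S,S'\subseteq[N]}.$$
In the Fourier basis, it represents the operator $v\mapsto T_\tau(F\cdot T_\tau v)$ on $L^2(\{\pm1\}^N;\mathbb R^R)$.

**Theorem 5.** Let $q>2$, $0<\tau\le1$ and $0<\rho\le\tau^2/(4\sqrt q)$. Write $\mathcal N(H)=\operatorname{tr}(H_-)^q$. Then
$$\mathbb E\,\mathcal N\big(T_\rho F(\xi)\big)\le\mathcal N\big(M_\tau(F)\big).$$

The matrix inequalities of Ball–Carlen–Lieb and Ben-Aroya–Regev–de Wolf control full Schatten norms. Here only negative parts appear, so the positive parts may be arbitrarily large.

**Proof.** The case $N=1$ says that, for symmetric $A,B$ of any dimension,
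$$\tfrac12\mathcal N(A+\rho B)+\tfrac12\mathcal N(A-\rho B)\le\mathcal N(M),\qquad M=\begin{pmatrix}A&\tau B\\ \tau B&\tau^2A\end{pmatrix}. \tag{2}$$
This case implies the theorem. Indeed, write $F=F_0+\xi_NF_1$, where $F_0,F_1$ do not depend on $\xi_N$. Then $M_\tau(F)$ has the form in (2), with $A=M_\tau(F_0)$ and $B=M_\tau(F_1)$. Apply (2), and then apply the induction hypothesis to $F_0\pm\rho F_1$. It remains to prove (2).

*Step 1: duality.* Put $\nu=q/(q-1)\in(1,2)$. Young's trace inequality, with equality at $Z=(H_-)^{q-1}$, gives
$$\mathcal N(H)=\sup_{Z\succeq0}\big\{-q\operatorname{tr}HZ-(q-1)\operatorname{tr}Z^\nu\big\}.$$
By continuity, the supremum may be restricted to $Z\succ0$.

Fix $Z_1,Z_{-1}\succ0$. Let $Z_s=Z_0+sY$, $s\in[-1,1]$, be the segment joining them, and let $g(s)=\operatorname{tr}Z_s^\nu$. It suffices to find $W\succeq0$ such that
$$\operatorname{tr}MW=\operatorname{tr}AZ_0+\rho\operatorname{tr}BY,\qquad \operatorname{tr}W^\nu\le\tfrac12\big(g(1)+g(-1)\big). \tag{3}$$

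Put $Q_s=Z_s^{1/2}$, $U=\frac12(Q_\rho+Q_{-\rho})$ and $V=\frac12(Q_\rho-Q_{-\rho})$. Then $U^2+V^2=Z_0$ and $UV+VU=\rho Y$. Hence
$$W=\begin{pmatrix}U\\ V/\tau\end{pmatrix}\begin{pmatrix}U& V/\tau\end{pmatrix}$$
satisfies the equality in (3). Moreover $\operatorname{tr}W^\nu=\operatorname{tr}P^\nu$, where $P=U^2+\tau^{-2}V^2$.

Let $\kappa=\max_{|s|\le1/2}g''(s)$. The next two steps show that
$$\operatorname{tr}P^\nu\le g(0)+\kappa/8\le\tfrac12\big(g(1)+g(-1)\big). \tag{4}$$

*Step 2: the second inequality in (4).* The integral representation of $z^{\nu-1}$ shows that the second derivative of $\operatorname{tr}Z^\nu$ in direction $Y$ is a positive multiple, depending only on $\nu$, of
$$\int_0^\infty\lambda^{\nu-1}\operatorname{tr}\big[(Z+\lambda)^{-1}Y(Z+\lambda)^{-1}Y\big]\,d\lambda.$$
This expression is decreasing in $Z$ for the semidefinite order, and homogeneous of degree $\nu-2$ in $Z$.

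For $|t|\le1$ and $|s|\le\frac12$ we have $Z_t\preceq2Z_0\preceq4Z_s$. Therefore $g''(t)\ge4^{\nu-2}\kappa\ge\kappa/4$, and
$$\tfrac12\big(g(1)+g(-1)\big)-g(0)=\tfrac12\int_{-1}^1(1-|t|)g''(t)\,dt\ge\kappa/8.$$

*Step 3: the first inequality in (4).* Fix $|s|\le\frac12$ and work in an eigenbasis of $Z_s$, with eigenvalues $z_a$. The derivative $\dot Q_s$ has entries $Y_{ab}/(\sqrt{z_a}+\sqrt{z_b})$. By the mean value theorem,
$$g''(s)=\nu\sum_{a,b}\frac{z_a^{\nu-1}-z_b^{\nu-1}}{z_a-z_b}Y_{ab}^2\ge\nu(\nu-1)\sum_{a,b}\max(z_a,z_b)^{\nu-2}Y_{ab}^2,$$
where the quotient is read as a derivative when $z_a=z_b$. Consequently
$$\operatorname{tr}(Z_s^{\nu-1}\dot Q_s^2)=\sum_{a,b}\frac{z_a^{\nu-1}Y_{ab}^2}{(\sqrt{z_a}+\sqrt{z_b})^2}\le\frac{\kappa}{\nu(\nu-1)}.$$

We have $P\preceq\tau^{-2}Z_0\preceq2\tau^{-2}Z_s$. Operator monotonicity of $z^{\nu-1}$ gives $P^{\nu-1}\preceq2\tau^{-2}Z_s^{\nu-1}$.

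The matrix $V$ is $\rho$ times the average of $\dot Q_s$ over $[-\rho,\rho]$. Jensen's inequality for the convex quadratic form $H\mapsto\operatorname{tr}(P^{\nu-1}H^2)$ therefore gives
$$\operatorname{tr}(P^{\nu-1}V^2)\le\frac{2\tau^{-2}\rho^2\kappa}{\nu(\nu-1)}.$$
Finally, $Z\mapsto\operatorname{tr}Z^\nu$ is convex and $P-Z_0\preceq\tau^{-2}V^2$, so
$$\operatorname{tr}P^\nu-g(0)\le\nu\operatorname{tr}\big(P^{\nu-1}(P-Z_0)\big)\le2\tau^{-4}\rho^2(q-1)\kappa\le\kappa/8.\qquad\blacksquare$$

From now on, given $N$ and an integer $d\ge1$, we set
$$q=\log_2(4+3N/d),\qquad\rho=\frac1{256\sqrt q}. \tag{5}$$

**Corollary 6.** Suppose that $\mathbb E\,v(\xi)^TF(\xi)v(\xi)\ge0$ for every $\mathbb R^R$-valued polynomial $v$ of degree at most $d$. Then
$$\mathbb E\,\|(T_\rho F(\xi))_-\|\le2\sqrt R\;2^{-d}\,\|F\|_2.$$

**Proof.** Let $M'=M_{1/2}(F)$. Bonami's inequality and the pointwise bound $|T_{1/2}v|\le T_{1/2}|v|$ give $\|T_{1/2}v\|_4\le\|v\|_2$. Hölder's inequality then gives $\|M'\|\le\|F\|_2$.

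Let $D$ denote $T_{1/4}$ acting on vector-valued functions, so that $M:=M_{1/8}(F)=DM'D$. Split $D=D_0+D_1$ into its parts of degree at most $d$ and greater than $d$. By hypothesis, $D_0M'D_0\succeq0$. Monotonicity of eigenvalues gives
$$\|M_-\|_{S_q}\le\|D_1M'D+D_0M'D_1\|_{S_q}\le2\|F\|_2\|D_1\|_{S_q}.$$
For $j>d$ we have $\binom Nj\le(3N/d)^j\le2^{qj}$. Hence
$$\|D_1\|_{S_q}^q=R\sum_{j>d}\binom Nj4^{-qj}\le R\,2^{-qd}.$$
Theorem 5 with $\tau=1/8$ gives $\mathbb E\|(T_\rho F)_-\|\le\|M_-\|_{S_q}$, and the claim follows. ∎

## 3. Calibrating an arbitrary semidefinite program

The next lemma is the factorization theorem of Gouveia–Parrilo–Thomas and Fiorini–Massar–Pokutta–Tiwary–de Wolf, with a rescaling in the spirit of Briët–Dadush–Pokutta.

**Lemma 7.** Let $K$ have size at most $R$, and let $\mathcal X\subseteq K$ be finite and nonempty. There are matrices $B(x)\succeq0$, $x\in\mathcal X$, of a common order at most $R+1$ and with trace at most $R+1$, such that the following holds. For every affine function $\varphi$ that is nonnegative on $K$, there is $A_\varphi\succeq0$ with
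$$\varphi(x)=\operatorname{tr}A_\varphi B(x)\quad(x\in\mathcal X),\qquad\operatorname{tr}A_\varphi\le\max_{\mathcal X}\varphi.$$

**Proof.** Write $K=\pi(\{Z\in L:Z\succeq0\})$ with $L$ an affine subspace. After passing to a face of the semidefinite cone, we may assume that $L$ contains a positive definite matrix. Strong duality then gives $\varphi(\pi Z)=\operatorname{tr}AZ+a$ on $L$, with $A\succeq0$ and $a\ge0$.

Choose a feasible preimage $Z_x$ of each $x$, and put $B(x)=Z_x\oplus1$ and $A_\varphi=A\oplus a$. Compress all these matrices to the span of the ranges of the $B(x)$.

Let $\bar B\succ0$ maximize the determinant on $\operatorname{conv}\{B(x)\}$. Apply a congruence to the $B(x)$, and the dual congruence to the $A_\varphi$, so that $\bar B=I$. First-order optimality gives $\operatorname{tr}(B(x)-I)\le0$. Also, $\operatorname{tr}A_\varphi=\operatorname{tr}A_\varphi\bar B$ is an average of values of $\varphi$ on $\mathcal X$. ∎

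**Proposition 8.** Let $X$ be a finitely supported random unit vector in $\mathbb R^N$, taking values in a set $K$ of size at most $R$. Let $\theta>0$ be such that all coordinates of $\theta X$ lie in $[-1,1]$. Let $d\ge1$, take $\rho$ from (5), and put
$$\Gamma_i^2=\sum_{j=0}^{2d}\frac{\theta^{2j}}{j!}\,\mathbb E|\langle X,X'\rangle|^{j+i}\qquad(i=0,1).$$
Then there are functions $y(\xi)\in\mathbb R$ and $z(\xi)\in\mathbb R^N$ with
$$\mathbb Ey=1,\qquad\mathbb E\langle\xi,z\rangle=\rho\theta,\qquad\|y\|_2\le\Gamma_0,\qquad\|z\|_2\le\Gamma_1,$$
that have the following property. Suppose that for each $\xi$ the inequality $\langle v(\xi),w\rangle\le\beta(\xi)$ holds for all $w\in K$, where $|v(\xi)|,|\beta(\xi)|\le\sqrt N$. Then
$$\mathbb E\langle v,z\rangle\le\mathbb E[\beta y]+4\sqrt N\,(R+1)^{3/2}\,2^{-d}\,\Gamma_0. \tag{6}$$

Informally, $z/y$ behaves like a point of $K$ whose inner product with $\xi$ is $\rho\theta$.

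**Proof.** For a function $b$ from the support of $X$ to a Euclidean space, define
$$F_b(\xi)=\sum_{|S|\le2d}\theta^{|S|}\,\xi^S\,\mathbb E[X^Sb(X)].$$
Each monomial $X^S$ with $|S|=j$ occurs $j!$ times among the coordinates of $X^{\otimes j}$. Hence Parseval's identity gives
$$\|F_b\|_2^2\le\sum_{j\le2d}\frac{\theta^{2j}}{j!}\big|\mathbb E[X^{\otimes j}\otimes b(X)]\big|^2=\sum_{j\le2d}\frac{\theta^{2j}}{j!}\mathbb E\big[\langle X,X'\rangle^j\langle b(X),b(X')\rangle\big]. \tag{7}$$

Let $y$ and $z$ be $T_\rho F_b$ for $b(x)=1$ and $b(x)=x$, respectively. The two norm bounds follow from (7). The two identities follow by reading off the coefficients of degree zero and one.

Now take $B$ from Lemma 7. By (7), $\|F_B\|_2\le(R+1)\Gamma_0$. The function $F_B$ is the truncation to degree $2d$ of
$$\mathbb E_X\Big[B(X)\prod_{a=1}^N\big(1+\theta\xi_a\langle X,e_a\rangle\big)\Big],$$
which is positive semidefinite for every $\xi$. If $u(\xi)$ has degree at most $d$, then $uu^T$ has degree at most $2d$, so the truncation does not affect the pairing with $uu^T$. Thus $\mathbb E\,u^TF_Bu\ge0$, and Corollary 6 gives
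$$\mathbb E\|(T_\rho F_B)_-\|\le2(R+1)^{3/2}2^{-d}\Gamma_0.$$

Fix $\xi$ and let $\varphi(w)=\beta(\xi)-\langle v(\xi),w\rangle$. Lemma 7 gives $\operatorname{tr}A_\varphi\le2\sqrt N$. Since $F_b$ is linear in $b$,
$$\beta(\xi)y(\xi)-\langle v(\xi),z(\xi)\rangle=\operatorname{tr}\big(A_\varphi\,T_\rho F_B(\xi)\big)\ge-2\sqrt N\,\|(T_\rho F_B(\xi))_-\|.$$
Averaging over $\xi$ proves (6). ∎

## 4. Proof of Theorem 1

We need a weak form of the known converse to the width bound, and include a proof.

**Lemma 9.** Let $\mathcal C\subseteq\mathbb R^p$ be a convex cone containing $0$. Put $\sigma(v)=\sup\{\langle v,w\rangle:w\in\mathcal C,\ |w|\le1\}$ and $\omega=\mathbb E\sigma(g)$, with $g$ standard Gaussian. Then
$$\mathbb P(\ker\Phi\cap\mathcal C=\{0\})\le2\cdot9^{m+1}e^{-\omega^2/32}.$$

**Proof.** Assume $\omega>0$. Append an independent Gaussian row to $\Phi$ to obtain $\Psi$. Take a $\frac14$-net of the unit sphere of $\mathbb R^{m+1}$ with at most $9^{m+1}$ points.

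The function $\sigma$ is sublinear and $1$-Lipschitz. By Gaussian concentration, outside an event of the stated probability, $|\sigma(\Psi^Ta)-\omega|\le\omega/4$ for every net point $a$. Sublinearity then bounds $\sigma(\Psi^Ta)$ on the whole sphere, from above by $5\omega/3$ and hence from below by $3\omega/4-5\omega/12>0$.

So the convex cone $\Psi\mathcal C$ lies in no half-space, and therefore equals $\mathbb R^{m+1}$. A preimage in $\mathcal C$ of $(0,\dots,0,1)$ is a nonzero element of $\ker\Phi$. ∎

**Step 1: parameters.** Since $\mathbb E\langle X,X'\rangle^2=|\mathbb EXX^T|^2\ge1/p$, condition (1) forces $\Lambda\le2\sqrt p$. Put
$$\theta^2=\Lambda/6,\qquad N=p^2,\qquad d=\lceil6\log_2R\rceil,\qquad r'=\min(r,\lfloor\Lambda\rfloor),\qquad\alpha=\varepsilon/8.$$
Embed $\mathbb R^p$ isometrically in $\mathbb R^N$ by repeating each coordinate $p$ times and dividing by $\sqrt p$. We identify vectors and sets with their images. The coordinates of $\theta X$ now lie in $[-1,1]$. Also,
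$$2d+1\le15\log_2R,\qquad4\sqrt N(R+1)^{3/2}2^{-d}\le1,\qquad\rho\theta\ge c\sqrt{\Lambda/\log p}.$$

Conditioning $X$ on an event of probability at least $\alpha$ multiplies each $\mathbb E|\langle X,X'\rangle|^j$ by at most $\alpha^{-2}$. By (1) and $j^j\le e^jj!$, every such conditional law satisfies
$$\Gamma_0^2\le\alpha^{-2}\sum_{j\ge0}2^{-j}\le\frac4{\alpha^2},\qquad\Gamma_1^2\le\frac e{\alpha^2\Lambda}\sum_{j\ge0}(j+1)2^{-j}\le\frac{16}{\alpha^2\Lambda}. \tag{8}$$

**Step 2: typical signals.** For $i\le r'$, let
$$K_i=\{w\in\mathbb R^p:f(x+c_i(w-X_i))\le f(x)\}.$$
Call $i$ *good* if the law of $X$ gives $K_i$ mass at least $\alpha$.

Given the other atoms, this mass is the distribution function of $f(x)$ evaluated at $f(x)$. It therefore stochastically dominates a uniform variable, and $i$ is bad with probability at most $\alpha$. By Markov's inequality, at least $r'/2$ indices are good with probability at least $1-\varepsilon/4$.

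The Gram matrix $H$ of $X_1,\dots,X_{r'}$ satisfies $\mathbb E|H-I|^2\le(2r'/\Lambda)^2\le4$. So $\|H\|\le5/\sqrt\varepsilon$ with probability at least $1-\varepsilon/4$.

Fix atoms for which both events hold and $f(x)<\infty$. It suffices to show that recovery now has probability at most $\varepsilon/2$ over $\Phi$.

**Step 3: the descent cone is wide.** Let $\mathcal C=\{t(w-x):t\ge0,\ f(w)\le f(x)\}$. By convexity, recovery fails if $\ker\Phi$ contains a nonzero point of $\mathcal C$.

Let $u(\xi)$ be the projection of $\xi$ onto the closure of $\mathcal C$ in $\mathbb R^N$. Put $v=\xi-u$ and $\Delta=\|u\|_2$. Then $v$ lies in the polar cone and $|v|\le\sqrt N$. Since $K_i-X_i\subseteq\mathcal C$,
$$\langle v(\xi),w\rangle\le\langle v(\xi),X_i\rangle\qquad\text{for all }w\in K_i.$$
We have $\sum_{i\le r'}\langle u,X_i\rangle^2\le\|H\|\,|u|^2$. Hence some good index $i$ satisfies
$$\|\langle u,X_i\rangle\|_2^2\le\frac{10\Delta^2}{r'\sqrt\varepsilon}.$$

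The set $K_i$ is an affine image of a sublevel set of $f$, so it has size at most $R$. Apply Proposition 8 to the law of $X$ conditioned on $K_i$, with $\beta=\langle v,X_i\rangle$. Using (8), $\|\langle\xi,X_i\rangle\|_2=1$ and $r'\le\Lambda$, we obtain
$$\begin{aligned}\rho\theta&=\mathbb E\langle v,z\rangle+\mathbb E\langle u,z\rangle\\&\le\big(1+\|\langle u,X_i\rangle\|_2\big)\Gamma_0+\Gamma_0+\Delta\Gamma_1\\&\le C'_\varepsilon\big(1+\Delta/\sqrt{r'}\big).\end{aligned}$$
If $C_\varepsilon$ is large enough, then $\rho\theta\ge2C'_\varepsilon$. It follows that $\Delta^2\ge c'_\varepsilon r'\Lambda/\log p$.

**Step 4: conclusion.** Extend $\sigma$ to $\mathbb R^N$ by the same formula. This does not change the law of $\sigma(g)$, and $\sigma(\xi)=|u(\xi)|$. Since $\mathbb E[g\mid\operatorname{sign}g]=\sqrt{2/\pi}\,\operatorname{sign}g$, Jensen's inequality and the Gaussian Poincaré inequality give
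$$\tfrac2\pi\Delta^2\le\mathbb E\sigma(g)^2\le\omega^2+1.$$
For $C_\varepsilon$ large and $c_\varepsilon$ small, Lemma 9 bounds the probability of recovery by $\varepsilon/2$. ∎

## 5. Lower bounds for tensors and sparse matrices

**Proof of Theorem 2(a).** Let $X=n^{-k/2}s_1\otimes\dots\otimes s_k$, with independent uniform sign vectors $s_i$. Then $\langle X,X'\rangle$ is a product of $k$ independent averages of $n$ signs. Khintchine's inequality gives
$$\|\langle X,X'\rangle\|_j\le(j/n)^{k/2}.$$
So (1) holds with parameter $n\big(n/(15\log_2R)\big)^{k/2-1}$. For $R\le2^n$ this is at least $c_kn$, which exceeds $C_\varepsilon\log(n^k)$ for large $n$. Apply Theorem 1. ∎

**Proof of Corollary 3.** Take $s$ disjoint blocks of $\lfloor n/s\rfloor$ coordinates. Form $u$ by placing $\pm s^{-1/2}$ at one position in each block, with all positions and signs independent and uniform. Bernstein's inequality gives $\|\langle u,u'\rangle\|_j\le C(\sqrt{j/n}+j/s)$.

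Let $v$ be an independent copy of $u$, and let $X=uv^T$. Then
$$\|\langle X,X'\rangle\|_j\le C'(j/n+j^2/s^2),$$
so (1) holds with $\Lambda=c\min(n,s^2/\log R)$. If the constant in the corollary is small enough, its hypothesis $m\ge1$ forces $\Lambda\ge C_\varepsilon\log(n^2)$. Apply Theorem 1 with $r=1$. ∎

## 6. Theta bodies attain the bound

We now prove Theorem 2(b). Put $t=2k\ell$ and $m_\ell=n(n/\ell)^{k/2-1}\sqrt{\log(2n/\ell)}$.

A *pseudo-expectation* is a linear functional $\tilde{\mathbb E}$ on polynomials of degree at most $2t$ in $u_1,\dots,u_k\in\mathbb R^n$. It must satisfy $\tilde{\mathbb E}1=1$, be nonnegative on squares, and vanish on multiples of each $|u_i|^2-1$. Let
$$\Theta=\{\tilde{\mathbb E}\,u_1\otimes\dots\otimes u_k\}.$$
This is the moment form of the theta body of [CRPW, §4.2], up to a factor of at most $k$ in the numbering of levels.

The set $\Theta$ is symmetric and convex, and it is compact because all pseudo-moments lie in $[-1,1]$. It contains the unit rank-one tensors and lies in the Euclidean unit ball. The moment matrix represents it with size at most $(kn+1)^t$. Our regularizer is the norm with unit ball $\Theta$.

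We use the key estimates of Haagerup and Thorbjørnsen [HT]. Let $Y_i$ be independent $n\times n$ matrices with independent standard complex Gaussian entries. Let $A_i$ be matrices with $D$ columns such that $\sum A_i^*A_i=\alpha I$ and $\sum A_iA_i^*=\beta I$, where $\eta=\alpha/\beta\ge1$. Put $S=\sum Y_i\otimes A_i$. Then, for $0\le s\le n/(2\eta)$,
$$\mathbb E\exp\Big(\pm\frac{s\,S^*S}{n\beta}\Big)\preceq\exp\Big(\pm(\sqrt\eta\pm1)^2s+\frac{(\eta+1)^2s^2}n\Big)I.$$
Put $L=\log(2nD)$. Taking traces and choosing $s=\min(n,\sqrt{nL})/(2\eta)$ gives
$$\mathbb E\|S^*S-n\alpha I\|\le C\big(n\sqrt{\alpha\beta}+\alpha\sqrt{nL}+\alpha L\big). \tag{9}$$

For a tensor $G$, let $\lambda(G)$ be the least constant such that
$$\tilde{\mathbb E}\langle G,v\otimes w\otimes u_3\otimes\dots\otimes u_k\rangle\le\lambda(G)\big(\tilde{\mathbb E}|v|^2\;\tilde{\mathbb E}|w|^2\big)^{1/2}$$
for all pseudo-expectations and all vectors $v,w$ of linear forms. The function $\lambda$ is a seminorm.

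**Lemma 10.** For a standard Gaussian tensor $G$, we have $\mathbb E\lambda(G)^2\le C_km_\ell$.

**Proof.** We lift to symmetric powers, as in the spectral methods of Hastings and Wein–El Alaoui–Moore. Let $\mathcal H_j=\operatorname{Sym}^j(\mathbb R^n)$. The creation operators $b_a:\mathcal H_j\to\mathcal H_{j+1}$ are defined by $b_a^Tu^{\otimes(j+1)}=\sqrt{j+1}\,u(a)\,u^{\otimes j}$. On $\mathcal H_j$ they satisfy
$$b_a^Tb_{a'}=\delta_{aa'}I+b_{a'}b_a^T,\qquad\sum_ab_ab_a^T=jI,\qquad\sum_ab_a^Tb_a=(n+j)I.$$

Let $h=\lfloor(k-2)/2\rfloor$ and $\gamma=(n+\ell)/(\ell+1)$. For $J\in[n]^{2h}$, using the operators between $\mathcal H_\ell$ and $\mathcal H_{\ell+1}$, put
$$A_J=(\ell+1)^{-h}\,b_{J_1}\otimes\dots\otimes b_{J_h}\otimes b_{J_{h+1}}^T\otimes\dots\otimes b_{J_{2h}}^T.$$
Then $\sum A_J^TA_J=\gamma^hI$ and $\sum A_JA_J^T=\gamma^hI$. Let
$$\psi=\bigotimes_{i=3}^{h+2}u_i^{\otimes\ell}\otimes\bigotimes_{i=h+3}^{2h+2}u_i^{\otimes(\ell+1)},$$
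and define $\psi'$ by exchanging $\ell$ and $\ell+1$. Empty products equal $1$. Modulo the sphere constraints,
$$|\psi|^2=|\psi'|^2=1,\qquad\psi'^TA_J\psi=\prod_{i=1}^{2h}u_{i+2}(J_i).$$
All polynomial vectors below have degree at most $t$. In each use of (9), we have $L\le C_k\ell\log(2n/\ell)\le C_k'n$.

*Even $k$.* Let $G_J$ be the $n\times n$ slices of $G$, and put $S=\sum G_J\otimes A_J$. Modulo the constraints, the polynomial to be bounded is $(v\otimes\psi')^TS(w\otimes\psi)$. Cauchy–Schwarz for $\tilde{\mathbb E}$ gives $\lambda(G)\le\|S\|$.

Let $Y=(G+iG')/\sqrt2$, with $G'$ an independent copy of $G$. Jensen's inequality and (9) give
$$\mathbb E\|S(G)\|^2\le2\,\mathbb E\|S(Y)\|^2\le C_kn\gamma^h\le C_k'm_\ell.$$

*Odd $k$.* The slices are now $G_{J,a}$, with $a\in[n]$ indexing the last mode. Put $S_a=\sum_JG_{J,a}\otimes A_J$ and $\phi=w\otimes\psi$. The polynomial to be bounded is $(v\otimes\psi')^T\sum_au_k(a)S_a\phi$. Modulo the constraints,
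$$\Big|\sum_au_k(a)S_a\phi\Big|^2=\frac1\ell(\phi\otimes u_k^{\otimes\ell})^TQ(\phi\otimes u_k^{\otimes\ell}),\qquad Q=\sum_{a,a'}S_a^*S_{a'}\otimes b_{a'}b_a^T.$$
Thus $\lambda(G)^2\le\lambda_{\max}(Q)/\ell$.

Since $\mathbb EQ(G')=n\ell\gamma^hI\succeq0$, we have $\mathbb E_{G'}Q(Y)\succeq Q(G)/2$. By Jensen's inequality, we may again pass to complex Gaussians at the cost of a factor $2$.

The commutation relation gives
$$Q=U^*U-(V^*V)\otimes I,\qquad U=\sum_aS_a\otimes b_a,\qquad V=\sum_aS_a\otimes e_a.$$
Apply (9) to $U$ with $(\alpha,\beta)=\gamma^h(n+\ell,\ell+1)$, and to $V$ with $(\alpha,\beta)=\gamma^h(n,1)$. The leading terms $n^2\gamma^h$ cancel, leaving
$$\mathbb E\lambda_{\max}(Q)\le C_k\gamma^h\Big(n\ell+n\sqrt{n\ell\log(2n/\ell)}\Big)\le C_k'\,\ell\,m_\ell.\qquad\blacksquare$$

**Proof of Theorem 2(b).** By scaling and orthogonal invariance, take $x=e_1^{\otimes k}$. Its theta-body norm is $1$. Write $u_i=s_ie_1+w_i$ with $w_i\perp e_1$, and let $Z=\tilde{\mathbb E}\,u_1\otimes\dots\otimes u_k\in\Theta$.

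Put $\pi_i=\prod_{j\ne i}s_j$. Modulo the constraints,
$$2(1-s_i\pi_i)-|w_i|^2=(s_i-\pi_i)^2+(1-\pi_i^2),$$
and $1-\pi_i^2$ is a sum of squares by telescoping. Hence
$$\tilde{\mathbb E}|w_i|^2\le2\langle x,x-Z\rangle\le2|Z-x|. \tag{10}$$

Split a standard Gaussian tensor as $G=G^0+\sum_{i<j}G^{ij}$. Here $G^0$ contains the entries with at most one index different from $1$, of which there are at most $kn$. The tensor $G^{ij}$ contains the entries whose first two indices different from $1$ occupy positions $i$ and $j$.

In the pairing with $G^{ij}$ we may replace $u_i,u_j$ by $w_i,w_j$, and $\langle G^{ij},x\rangle=0$. Let $\lambda_{ij}$ be the seminorm $\lambda$ of $G^{ij}$, with modes $i,j$ placed first. By (10),
$$\langle G,Z-x\rangle\le\Big(|G^0|+2\sum_{i<j}\lambda_{ij}\Big)|Z-x|\qquad\text{for all }Z\in\Theta.$$
By Jensen's inequality, setting entries of $G$ to zero does not increase $\mathbb E\lambda^2$. Lemma 10 therefore bounds the Gaussian width of the descent cone at $x$, intersected with the sphere, by $C_k\sqrt{m_\ell}$.

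By [CRPW, Corollary 3.3], a width $\omega$ with $m\ge\omega^2+1$ gives recovery with probability at least $1-\exp\big(-\frac12(m/\sqrt{m+1}-\omega)^2\big)$. This proves the theorem. ∎

The descent cone of the atomic norm is contained in that of $\Theta$. Taking $\ell=n$ therefore also gives the $O(n)$ bound for the atomic norm quoted in the introduction.

## 7. The cut polytope

**Proof of Theorem 4.** Fix a small constant $\delta>0$ and let $n$ be large. Put
$$d=\lceil\delta n\rceil,\qquad N=\lceil\delta^{-3}\rceil n,\qquad\theta^2=\frac n{100\sqrt\delta}\le N.$$

*Step 1: an auxiliary polytope.* For a triple $e=(i,j,l)\in[n]^3$ and $s\in\{\pm1\}^n$, write $s_e=s_is_js_l$ and $\bar s=\frac1n\sum_is_i$. Sample $N$ triples independently and uniformly. Hoeffding's inequality and a union bound show that some list of triples satisfies
$$\Big|\frac1N\sum_es_e-\bar s^{\,3}\Big|\le2\sqrt{n/N}\le2\delta^{3/2}\qquad\text{for all }s.$$
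Fix such a list. Let $a(s)=N^{-1/2}(s_e)_e$ and $K=\operatorname{conv}\{a(s)\}$, and suppose that $K$ has size at most $R$.

*Step 2: $R$ is exponential.* Let $X=a(s)$ with $s$ uniform. Then $\langle X,X'\rangle$ has the law of $\frac1N\sum_es_e$. For $j\le2d\le3\delta n$, Khintchine's inequality gives
$$\|\langle X,X'\rangle\|_j\le(3j/n)^{3/2}+2\delta^{3/2}\le29\delta^{3/2}.$$
Hence $\Gamma_0^2\le e^{0.29\delta n}$, and so $\Gamma_0\le2^{d/4}$.

Apply Proposition 8 with
$$v(\xi)=\xi,\qquad\beta(\xi)=\max\Big(3\sqrt n,\ \max_s\langle\xi,a(s)\rangle\Big)\le\sqrt N.$$
Hoeffding's inequality gives $\mathbb P(\beta>3\sqrt n)\le2^ne^{-9n/2}\le e^{-2n}$. Since $\mathbb Ey=1$, Cauchy–Schwarz gives
$$\mathbb E[\beta y]\le3\sqrt n+\sqrt N\,e^{-n}\,2^{d/4}\le4\sqrt n.$$
Therefore (6) yields
$$\rho\theta\le4\sqrt n+4\sqrt N(R+1)^{3/2}2^{-3d/4}.$$
On the other hand, (5) gives $\rho\theta\ge c\,\delta^{-1/4}(\log(1/\delta))^{-1/2}\sqrt n$ with $c$ absolute. Fix $\delta$ so that this is at least $5\sqrt n$. Since $N/n$ is constant, we conclude that $R+1\ge c'2^{\delta n/2}$.

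*Step 3: reduction to the cut polytope.* The polytope $\mathrm{CUT}_{n+N+1}$ is affinely isomorphic to $\operatorname{conv}\{bb^T:b\in\{0,1\}^{n+N}\}$. Index the bits as $b_i$ for $i\in[n]$ and $b_e$ for the listed triples. For $e=(i,j,l)$, the inequality
$$b_ib_j-2b_e(b_i+b_j)+3b_e\ge0$$
is valid and linear in $bb^T$. It is tight exactly when $b_e=b_ib_j$.

Consider the face on which all these inequalities are tight. At its vertices $b_ib_jb_l=b_eb_l$, so each product $(1-2b_i)(1-2b_j)(1-2b_l)$ is an affine function of $bb^T$. Thus $K$ is an affine image of a face of $\mathrm{CUT}_{n+N+1}$.

Taking faces and affine images does not increase size. Finally, $N$ is a constant multiple of $n$, and each cut polytope is a projection of every larger one. The theorem follows. ∎

## 8. Scope

The lower bounds use no complexity assumption. The regularizer may depend on the distribution of the atoms, on the weights, and on $r$ and $m$. As in [CRPW], it is fixed before $\Phi$ is drawn. No claim is made about algorithms outside this framework. The matching tensor upper bound is proved for rank one, and the exact logarithmic factors remain open.

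## Principal references

[CRPW] V. Chandrasekaran, B. Recht, P. A. Parrilo and A. S. Willsky, *The convex geometry of linear inverse problems*, Found. Comput. Math. 12 (2012), 805–849.

[HT] U. Haagerup and S. Thorbjørnsen, *Random matrices and K-theory for exact C\*-algebras*, Doc. Math. 4 (1999), 341–450.

Apart from textbook facts, these are the only results used without proof, and both are needed only for Theorem 2(b).
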